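\documentclass[10pt,a4paper]{scrartcl}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\def\Rl{{\mathbb R}}\def\Cx{{\mathbb C}}\def\Zl{{\mathbb Z}}
\def\Fl{{\mathbb F}_2}\def\Tl{{\mathbb T}}\def\Ex{{\mathbb E}}
\def\HH{{\mathcal H}}\def\WW{{\mathcal W}}\def\XX{{\mathcal X}}
\def\Qm{{\mathsf Q}}\def\idty{{\mathbf 1}}
\def\tr{\mathop{\rm Tr}\nolimits}
\def\dW{{\rm dist}}

\begin{document}
\title{Universality of quadrature measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any $k$ pairwise non-commuting quadratures of a single mode contain every family of $k$ observables of a finite-level system. After a suitable isometric embedding, the $j$th observable is exactly the restriction of a function of the $j$th quadrature. Moreover, one fixed binning of the outcomes reproduces all noisy measurements exactly, on states which are Schwartz operators. The main tool is a theorem saying that Parseval's identity is essentially the only relation between the values of a vector valued Walsh series and the directions of its coefficients. As applications we show that all finite-dimensional quantum correlations can be produced by homodyne detection at prescribed angles, that for any finite set of quadratures there are states which each of them distinguishes perfectly, and that every Banach space operator of Fourier type 2 factors through a Hilbert space.
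\end{abstract}

\section{Introduction}

The quadratures $Q\cos\theta+P\sin\theta$ are the most accessible observables of a continuous variable system. In optics they are measured by homodyne detection, and in mechanics by locating a free particle at a given time. They are also very special, since their distributions are marginals of one Wigner function. It is natural to ask which traces this structure leaves in the statistics of finitely many quadratures $Q_1,\dots,Q_k$.

One instance of this question is the Pauli problem. In their study of Schwartz operators, Keyl, Kiukas and Werner \cite{KKW} prove that an analytic state is fixed by its mixed moments in $Q$ and $P$, and contrast this with the failure of the two separate distributions to fix it. Adding further quadratures was proposed by Jaming \cite{Jaming}. Three of them never determine all pure states \cite{CHST}. For angles with rational cotangents, Andreys and Jaming \cite{AJ}, extending an example of Janssen \cite{Janssen}, found states whose distributions have disjoint supports in each of the given quadratures. Recently Fang and Hou \cite{FH} proved that no finite set of quadratures determines all pure states.

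A second instance concerns Bell inequalities. Homodyne detection can approach the quantum bounds of the CHSH and Mermin inequalities \cite{Wenger,Acin}, and Kiukas and Werner \cite{KW} analysed the maximal CHSH violation by position measurements. Relatedly, the code of Gottesman, Kitaev and Preskill \cite{GKP} represents the Pauli operators of a finite system by periodic functions of quadratures. In all of these results the measurements being imitated are of a special kind: they commute, or there are two of them with two outcomes each, or they come from a finite Heisenberg group.

In the present paper we show that no such restriction is needed. Let $Q_1,\dots,Q_k$ be pairwise non-commuting quadratures on $\HH=L^2(\Rl)$, and let $A_1,\dots,A_k$ be \emph{arbitrary} hermitian $n\times n$ matrices. Then there are an isometry $V:\Cx^n\to\HH$ and bounded Borel functions $u_j$ such that
\begin{equation}\label{main}
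u_j(Q_j)\,V=V\!A_j,\qquad j=1,\dots,k;
\end{equation}
cf.\ Thm.~\ref{thm:main}. Non-uniqueness in the Pauli problem already follows from the case $A_1=\dots=A_k$. To our knowledge \eqref{main} is new even for position and momentum, and even as an approximate identity.

The proof has two parts. In Sect.~\ref{sec:walsh} we prescribe the value distribution of a vector valued Walsh series and the directions of its coefficients independently. As in Kwapie\'n's characterisation of Hilbert spaces \cite{Kwapien}, each of the two is linked to a Gaussian by the central limit theorem. The new step joins the two links into a single Fourier transform, using unique factorisation of polynomials. In Sect.~\ref{sec:univ} we use such series as corrections in an iteration modelled on Nash's construction of isometric embeddings \cite{Nash}. It rests on the fact, used in \cite{AJ} for approximate solutions, that a fast modulation in one quadrature is a long translation in all others. We apply the result to Bell correlations in Sect.~\ref{sec:bell} and to the Pauli problem in Sect.~\ref{sec:pauli}. Finally, in Sect.~\ref{sec:banach} we extend Kwapie\'n's theorem from spaces to operators, which answers a question left open in \cite{PW,Hinrichs}.

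\section{Preliminaries and notations}

\subsection{Quadratures and measurements}

Let $Q,P$ be position and momentum on $\HH=L^2(\Rl)$, and $H=\frac12(Q^2+P^2)$. Throughout we fix angles $\theta_1,\dots,\theta_k$ which are distinct modulo $\pi$, and put
\[
F_j=e^{-i\theta_jH},\qquad Q_j=F_j^*QF_j=Q\cos\theta_j+P\sin\theta_j .
\]
The spectral projection of $Q_j$ for a Borel set $B$ is denoted by $\Qm_j(B)$. We write $\psi^j=F_j\psi$, so that $Q_j$ acts on $\psi^j$ as multiplication by $x$. Since $F_lQ_jF_l^*$ is the quadrature with angle $\theta_j-\theta_l$, we have
\begin{equation}\label{shift}
(e^{isQ_j}\psi)^l(x)=c(x)\,\psi^l(x-\kappa_{lj}s),\qquad \kappa_{lj}=\sin(\theta_l-\theta_j),
\end{equation}
with a function $c$ of modulus one which does not depend on $\psi$. Note that $\kappa_{lj}\neq0$ for $l\ne j$. The Weyl operator $W(q,p)$ translates $Q_j$ by $q\cos\theta_j+p\sin\theta_j$.

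A \emph{measurement} with $r$ outcomes is a family of positive operators $E_1,\dots,E_r$ with sum $\idty$. It is \emph{sharp} if these are projections. A \emph{binning} is a partition of $\Rl$ into Borel sets $B_1,\dots,B_r$.

We let $\HH_0$ be the linear span of the Hermite functions. A density operator whose range is spanned by finitely many vectors from $\HH_0$ is said to have \emph{bounded photon number}, and likewise for several modes. Such operators are Schwartz operators in the sense of \cite{KKW}.

\subsection{Random vectors}

Let $\XX$ be a separable real Hilbert space. A complex space is regarded as a real one with scalar product $(x,y)={\rm Re}\langle x|y\rangle$, and $x\otimes x$ is the real linear operator $y\mapsto(x,y)x$. All random vectors are assumed to be square integrable. A function on a finite set or on a torus is a random vector with respect to the uniform measure. A random vector is \emph{simple} if it has finitely many values. Every random vector is a mean square limit of simple ones whose values are among its own.

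We write $\dW(Y,Z)$ for the quadratic Wasserstein distance between the laws of $Y$ and $Z$, i.e.\ the infimum of $(\Ex\|Y-Z\|^2)^{1/2}$ over all couplings. We need three standard facts.
\begin{itemize}
\item Convergence in $\dW$ is equivalent to weak convergence together with convergence of $\Ex\|\cdot\|^2$ \cite[Thm.~6.9]{Villani}.
\item For two functions on the same finite set the infimum is attained by a permutation (Birkhoff's theorem).
\item The central limit theorem holds for centred, square integrable, independent and identically distributed vectors in $\XX$ \cite[Ch.~10]{LT}.
\end{itemize}

For a centred $Y$ let $\gamma_Y$ be the centred Gaussian with the same covariance $\Ex\,Y\otimes Y$, and put
\[
\rho(Y,Z)=\dW(\gamma_Y,\gamma_Z).
\]
This is a metric on covariances. Considering the Gaussian with the joint covariance of $(Y,Z)$, or adding an independent Gaussian, we get
\begin{equation}\label{rho}
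\rho(Y,Z)^2\le\Ex\|Y-Z\|^2,\qquad\quad \rho(Y,Z)^2\le\tr R\quad\text{if }\ \Ex\,Y\otimes Y-\Ex\,Z\otimes Z=R\ge0 .
\end{equation}

\begin{lem}\label{empirical}
Let $\mu_M$ be random probability measures on $\XX$, and let $X_M,X_M'$ be two conditionally independent samples from $\mu_M$. Suppose that the law of $(X_M,X_M')$ converges weakly to $\gamma\times\gamma$, and that $\int\|x\|^2d\mu_M\to\int\|x\|^2d\gamma<\infty$ in probability. Then $\dW(\mu_M,\gamma)\to0$ in probability.
\end{lem}
\begin{proof}
For bounded continuous $\varphi$, the mean of $\int\varphi\,d\mu_M$ tends to $\int\varphi\,d\gamma$ and its variance tends to zero. Countably many $\varphi$ suffice to test weak convergence. Hence every subsequence has a further one along which $\mu_M\to\gamma$ weakly and with second moments, almost surely.
\end{proof}

\section{Values and coefficients of Walsh series}\label{sec:walsh}

The characters of the group $\Fl^N$ are the Walsh functions $w_e(x)=(-1)^{e\cdot x}$. A function $S:\Fl^N\to\XX$ has coefficients $\widehat S(e)=2^{-N}\sum_xw_e(x)S(x)$, and the same notation is used on any finite vector space over $\Fl$. We call $q:\XX\to\Rl$ \emph{homogeneous} if it is continuous and $q(cx)=c^2q(x)$ for all $c\in\Rl$. In that case $|q(x)|\le C\|x\|^2$, and we put
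\[
q[S]=\sum_eq\bigl(\widehat S(e)\bigr).
\]
If $q$ is a quadratic form, then $q[S]=\Ex\,q(S)$ by Parseval's identity. The aim of this section is to show that nothing else connects the numbers $q[S]$ with the law of $S$.

\begin{thm}\label{thm:walsh}
Let $Y,Z$ be centred random vectors in $\XX$, let $q_1,\dots,q_s$ be homogeneous, and let $\epsilon>0$. Then there are $N$ and a function $S:\Fl^N\to\XX$ with $\widehat S(0)=0$ such that
\[
\dW(S,Y)\le\rho(Y,Z)+\epsilon,\qquad \bigl|q_\sigma[S]-\Ex\,q_\sigma(Z)\bigr|\le\epsilon\quad(\sigma=1,\dots,s).
\]
\end{thm}

The proof consists of three steps.
\begin{itemize}
\item \textbf{The Gaussian link.} We find a function $g$ with the right coefficients, whose values, used in a different order as coefficients, give the right law (Subsect.~\ref{sec:link}).
\item \textbf{Removing the rearrangement.} This involves two Fourier transforms with a permutation in between. We realise them by one Fourier transform on a larger group (Subsect.~\ref{sec:rearr}).
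\item \textbf{Filling.} The resulting function has small support, which we enlarge in Subsect.~\ref{sec:fill}.
\end{itemize}

\subsection{The Gaussian link}\label{sec:link}

Let $G=\Fl^M$. For $g:G\to\XX$ and a permutation $\pi$ of $G$ we define a function on $\Fl\times G$ by
\begin{equation}\label{gpi}
g^\pi(y_0,y)=2^{-M/2}\Bigl((-1)^{y_0}g(\pi0)+\sum_{e\ne0}w_e(y)\,g(\pi e)\Bigr).
\end{equation}
The extra variable $y_0$ only serves to make the mean zero.

\begin{lem}\label{link}
In the situation of Thm.~\ref{thm:walsh} there are $M$, $g$ and $\pi$ with $\dW(g^\pi,Y)\le\rho(Y,Z)+\epsilon$ and $|q_\sigma[g]-\Ex\,q_\sigma(Z)|\le\epsilon$ for all $\sigma$.
\end{lem}
\begin{proof}
Take independent copies $Z_1,\dots,Z_M$ of $Z$ and $Y_x$, $x\in G$, of $Y$. Define three random functions on $G$:
\[
g(x)=M^{-1/2}\sum_{\mu=1}^M(-1)^{x_\mu}Z_\mu,\qquad f(x)=Y_x,\qquad v(e)=2^{-M/2}\sum_{x}w_e(x)Y_x .
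\]
The following limits hold in probability as $M\to\infty$. By the law of large numbers, $q_\sigma[g]=M^{-1}\sum_\mu q_\sigma(Z_\mu)\to\Ex\,q_\sigma(Z)$ and $2^{-M/2}v(0)\to0$. Likewise the mean square of $g$ tends to $\Ex\|Z\|^2$, and the common mean square of $f$ and $v$ tends to $\Ex\|Y\|^2$.

For independent uniform $x,x'$, the pair $(g(x),g(x'))$ is a normalised sum of independent copies of $(\varepsilon Z,\varepsilon'Z)$, with independent random signs $\varepsilon,\varepsilon'$. Its law therefore tends to $\gamma_Z\times\gamma_Z$. For distinct nonzero $e,e'$, the pair $(w_e,w_{e'})$ takes each of its four values $2^{M-2}$ times. Applying the central limit theorem to these four groups of terms shows that the law of $(v(e),v(e'))$ tends to $\gamma_Y\times\gamma_Y$. By Lemma~\ref{empirical},
\[
\dW(g,\gamma_Z)\to0,\qquad\dW(v,\gamma_Y)\to0,\qquad\dW(f,Y)\to0 .
\]

For large $M$ we fix an outcome for which all these errors are small, and choose $\pi$ with $2^{-M}\sum_e\|v(e)-g(\pi e)\|^2=\dW(v,g)^2$. Since $f=2^{-M/2}\sum_ew_e\,v(e)$, Parseval's identity bounds the $L^2$ distance between $g^\pi(y_0,y)$ and $f(y)$ by $\dW(v,g)+2\cdot2^{-M/2}\|v(0)\|$. The claim follows.
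\end{proof}

\subsection{Removing the rearrangement}\label{sec:rearr}

The idea is to arrange many copies of the values of $g$ in a sparse array. Every column should be an affine image of $G$ in the original order, and almost every row a linear image in the permuted order. This is possible because distinct linear forms, which satisfy many additive relations, satisfy no multiplicative ones.

\begin{lem}\label{rearr}
Let $g$ and $\pi$ be arbitrary, and let $\epsilon>0$. There are a finite vector space $\Gamma$ over $\Fl$, a subset $\Omega\subset\Gamma$ of density $p>0$, a number $\tau\in[1-\epsilon,1]$, and a function $S_0:\Gamma\to\XX$ vanishing outside $\Omega$, such that $\widehat{S_0}(0)=0$,
\[
\dW(S_0|_\Omega,g^\pi)\le\epsilon,\qquad\text{and}\qquad q[S_0]=\tau p\,q[g]\quad\text{for all homogeneous }q .
\]
\end{lem}
\begin{proof}
We work in the field of rational functions $\Fl(T_0,\dots,T_M)$. For $e\in G$ put
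\[
\ell_e=T_0+\sum_{\mu=1}^M(\pi e)_\mu T_\mu,\qquad\quad
\ell'_e=\sum_{\mu=1}^Me_\mu T_\mu\quad(e\neq0),\qquad \ell'_0=T_0 .
\]
Each of the two families consists of distinct nonzero linear forms, hence of pairwise non-associated primes of $\Fl[T_0,\dots,T_M]$. By unique factorisation the maps
\[
\alpha(c)=\prod_{e\in G}\ell_e^{\,c_e},\qquad\beta(c)=\prod_{e\in G}(\ell'_e)^{-c_e},\qquad c\in\Zl^G,
\]
are injective. If $\delta_e$ denotes the unit vectors of $\Zl^G$, then
\begin{equation}\label{ab}
\alpha(c+\delta_e)=\alpha(c)\ell_e,\qquad\beta(c-\delta_e)=\beta(c)\ell'_e .
\end{equation}

Let $K=\{1,\dots,L\}^G$, $K^+=\bigcup_e(K+\delta_e)$ and $K^-=\{2,\dots,L\}^G\subset K^+$. These sets have asymptotically the same size as $L\to\infty$. Let $U$ be the $\Fl$-linear span of all $\alpha(c)$, $\beta(c)$, $\alpha(c)T_\mu$, $\beta(c)T_\mu$ with $c\in K\cup K^+$ and $0\le\mu\le M$, and let $\widehat U$ be its group of characters. On $\Gamma=U\times\widehat U$ define
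\[
S_0(x,\eta)=2^{-M/2}\sum_{c\in K}\sum_{e\in G}1\bigl[x=\alpha(c+\delta_e)\bigr]\;\eta(\beta(c))\;g(\pi e).
\]
This vanishes outside $\Omega=\alpha(K^+)\times\widehat U$, which has density $p=|K^+|/|U|$.

We first compute the values. For $c\in K^-$, injectivity of $\alpha$ and \eqref{ab} give
\[
S_0(\alpha(c),\eta)=2^{-M/2}\sum_e\eta\bigl(\beta(c)\ell'_e\bigr)\,g(\pi e)=g^\pi(y_0,y),\qquad\text{where }(-1)^{y_\mu}=\eta(\beta(c)T_\mu).
\]
The elements $\beta(c)T_\mu$ are linearly independent, so $(y_0,y)$ is uniformly distributed when $\eta$ is. For $c\in K^+\setminus K^-$ the values are bounded independently of $L$. Hence $\dW(S_0|_\Omega,g^\pi)\to0$ as $L\to\infty$.

We now compute the coefficients. The characters of $\Gamma$ are $(x,\eta)\mapsto\xi(x)\eta(b)$ with $\xi\in\widehat U$, $b\in U$. The coefficient vanishes unless $b\in\beta(K)$, and in particular it vanishes for the trivial character. For $b=\beta(c)$ with $c\in K$, injectivity of $\beta$ and \eqref{ab} give
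\[
\widehat{S_0}(\xi,b)=\frac{2^{-M/2}}{|U|}\sum_e\xi\bigl(\alpha(c)\ell_e\bigr)\,g(\pi e)
=\frac{2^{M/2}}{|U|}\,\xi(\alpha(c)T_0)\,\widehat g(z),
\]
where $(-1)^{z_\mu}=\xi(\alpha(c)T_\mu)$ for $\mu=1,\dots,M$. Each $z\in G$ occurs for $2^{-M}|U|$ characters $\xi$. Therefore $q[S_0]=(|K|/|U|)\,q[g]$, which is the claim with $\tau=|K|/|K^+|$.
\end{proof}

\subsection{Filling}\label{sec:fill}

\begin{proof}[Proof of Thm.~\ref{thm:walsh}]
Take $g,\pi$ from Lemma~\ref{link} and $S_0$ from Lemma~\ref{rearr}, with a smaller $\epsilon$. On $\Gamma^J$ put
\[
S(x_1,\dots,x_J)=\sum_{\nu=1}^J\Bigl(\prod_{\mu<\nu}1_{\Gamma\setminus\Omega}(x_\mu)\Bigr)S_0(x_\nu).
\]
Thus $S=S_0(x_\nu)$ for the first $\nu$ with $x_\nu\in\Omega$, and $S=0$ if there is none. Hence $\dW(S,S_0|_\Omega)\to0$ as $J\to\infty$.

Since $\widehat{S_0}(0)=0$, the $\nu$th term involves only characters whose last nontrivial component is the $\nu$th. So $\widehat S(0)=0$, and different terms involve different characters. The coefficients of the $\nu$th term are the products of those of $S_0$ with those of the bracket. The latter are real, and their squares add up to $(1-p)^{\nu-1}$. Therefore
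\[
q[S]=\sum_{\nu=1}^J(1-p)^{\nu-1}q[S_0]\ \longrightarrow\ p^{-1}q[S_0]=\tau\,q[g]\qquad(J\to\infty).\qedhere
\]
\end{proof}

\begin{cor}\label{trig}
If $\XX$ is a complex Hilbert space, then Thm.~\ref{thm:walsh} also holds with a trigonometric polynomial $S(t)=\sum_{m\in\Zl^N\setminus\{0\}}e^{im\cdot t}S_m$ on a torus $\Tl^N$, and with $q[S]=\sum_mq(S_m)$.
\end{cor}
\begin{proof}
Substitute $(-1)^{x_\mu}={\rm sign}\cos t_\mu$, which preserves the law of $S$. Then $w_e$ becomes a function of norm one with real Fourier coefficients, supported on the $m$ with $m\equiv e$ modulo 2. These supports are disjoint for different $e$, so $q[S]$ is unchanged. Finally truncate the Fourier series.
\end{proof}

\section{Universality}\label{sec:univ}

We can now turn to the main result. Eq.~\eqref{main} follows from part (a), applied to the spectral projections of the $A_j$.

\begin{thm}\label{thm:main}
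For $j=1,\dots,k$ let $(E_{j,a})_{a=1}^r$ be a sharp measurement on $\Cx^n$.
\begin{itemize}
\item[(a)] There are an isometry $V:\Cx^n\to\HH$ and binnings $(B_{j,a})_{a=1}^r$ such that
\begin{equation}\label{intertwine}
\Qm_j(B_{j,a})\,V=VE_{j,a}\qquad\text{for all }j,a .
\end{equation}
\item[(b)] If an isometry $V_0$ satisfies \eqref{intertwine} for some binnings, up to errors of norm at most $\eta$, then we can choose $V$ in (a) with $\|V-V_0\|\le C\sqrt\eta$. Here $C$ depends only on $k,n,r$.
\end{itemize}
\end{thm}

The section is organised as follows.
\begin{itemize}
\item \textbf{Defects.} In Subsect.~\ref{sec:defects} we express the failure of \eqref{intertwine} by a nonlinear quantity, the defect, and a quadratic one, the imbalance.
\item \textbf{One quadrature.} In Subsect.~\ref{sec:one} we show that a random vector which cancels the imbalance can be turned into a correction which removes the defect.
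\item \textbf{All quadratures.} The correction must not spoil the quadratures treated earlier. This is arranged by an induction in Subsect.~\ref{sec:all}.
\item \textbf{A single binning} for all measurements is constructed in Subsect.~\ref{sec:single}.
\end{itemize}

\subsection{Defects and imbalances}\label{sec:defects}

Let $\WW=L^2(\Rl;\Cx^n)$, with $F_j$ and $Q_j$ acting on each component. To $\Psi\in\WW$ we associate the map $V_\Psi v=\sum_\mu v_\mu\Psi_\mu$ from $\Cx^n$ to $\HH$, and the Gram matrix
\[
\mathcal G(\Psi)=\int|\Psi(x)\rangle\langle\Psi(x)|\,dx=\mathcal G(\Psi^j).
\]
We call $\Psi$ \emph{isotropic} if $\mathcal G(\Psi)$ is a multiple of $\idty$, i.e.\ if $V_\Psi$ is a multiple of an isometry. If $\mathcal G(\Psi)$ is close to $s\idty$ with $s>0$, then $\Psi'=\sqrt s\,\mathcal G(\Psi)^{-1/2}\Psi$ has Gram matrix $s\idty$, and $\|\Psi'-\Psi\|^2=\tr(\sqrt s-\mathcal G(\Psi)^{1/2})^2$ is small. We refer to this operation as \emph{normalising}.

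Let $P_{j,a}$ be the transpose of $E_{j,a}$. For a real or complex linear operator $M$ on $\Cx^n$, let $\Delta_jM=M-\sum_aP_{j,a}MP_{j,a}$ be its off-diagonal part. The \emph{defect} and the \emph{imbalance} of $\Psi$ are
\[
d_j(\Psi)=\int\sum_{a\ne b}|P_{j,a}\Psi^j(x)|\,|P_{j,b}\Psi^j(x)|\,dx,\qquad
b_j(\Psi)(x)=\Delta_j\bigl(\Psi^j(x)\otimes\Psi^j(x)\bigr).
\]
Thus $b_j(\Psi)$ is an integrable function with values in the real symmetric $2n\times2n$ matrices, which we equip with the operator norm. Both $d_j$ and $b_j$ are multiplied by $c^2$ when $\Psi$ is multiplied by $c\in\Rl$. By the Cauchy--Schwarz inequality $d_j(\Psi)\le n\|\Psi\|^2$, and
\begin{equation}\label{lip}
|d_j(\Psi)-d_j(\Phi)|+\|b_j(\Psi)-b_j(\Phi)\|_1\le3n\,\|\Psi-\Phi\|\,(\|\Psi\|+\|\Phi\|).
\end{equation}

If $d_j(\Psi)=0$, there is a binning such that $\Psi^j(x)$ lies in the range of $P_{j,a}$ for almost all $x\in B_{j,a}$. As $(V_\Psi v)^j(x)=v^{\mathsf T}\Psi^j(x)$, this says precisely that $\Qm_j(B_{j,a})V_\Psi=V_\Psi E_{j,a}$. So we are looking for a nonzero isotropic $\Psi$ all of whose defects vanish.

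\begin{lem}\label{sep}
Let $Z_1,\dots,Z_M\in\WW$, let $\omega_1,\dots,\omega_M$ be distinct real numbers, and let $|c_\nu|=1$. Put $\Phi_\nu=c_\nu e^{i\lambda\omega_\nu Q_j}Z_\nu$ and $\Phi=\sum_\nu\Phi_\nu$. As $|\lambda|\to\infty$ we have, uniformly in the $c_\nu$ and for all $l\ne j$,
\[
\mathcal G(\Phi)\to\sum_\nu\mathcal G(Z_\nu),\qquad d_l(\Phi)\to\sum_\nu d_l(Z_\nu),\qquad\Bigl\|b_l(\Phi)-\sum_\nu b_l(\Phi_\nu)\Bigr\|_1\to0 .
\]
\end{lem}
\begin{proof}
The first limit is the Riemann--Lebesgue lemma. For the others we may assume, by \eqref{lip}, that the $Z_\nu^l$ have compact support. By \eqref{shift}, $d_l(\Phi_\nu)=d_l(Z_\nu)$, and the $\Phi^l_\nu$ have disjoint supports for large $|\lambda|$.
\end{proof}

\subsection{Correcting one quadrature}\label{sec:one}

We start with the corresponding problem at a single point $x$.

\begin{lem}\label{point}
Let $\psi\in\Cx^n$, and let $w$ be a positive definite real symmetric operator on $\Cx^n$ with $\Delta_j(\psi\otimes\psi+w)=0$. Then there is a centred random vector $y$ with covariance $w$ such that $\psi+y$ always lies in the range of one of the $P_{j,a}$.
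\end{lem}
\begin{proof}
Write $M=\psi\otimes\psi+w=\bigoplus_aM_a$ and $\psi_a=P_{j,a}\psi$, omitting zero projections. The numbers $p_a^0=(\psi_a,M_a^{-1}\psi_a)$ have sum $(\psi,M^{-1}\psi)<1$. Increase them by equal amounts to get $p_a>p^0_a$ with $\sum_ap_a=1$. Then $M_a\ge\psi_a\otimes\psi_a/p_a$. With probability $p_a$, let $\psi+y$ be the Gaussian in the range of $P_{j,a}$ with mean $\psi_a/p_a$ and covariance $M_a/p_a-\psi_a\otimes\psi_a/p_a^2$. Then $\psi+y$ has mean $\psi$ and second moment $M$.
\end{proof}

\begin{prop}\label{one}
Let $\Psi\in\WW$, let $Z$ be a simple random vector in $\WW$, and put
\[
\beta=\|b_j(\Psi)+\Ex\,b_j(Z)\|_1,\qquad R^2=\|\Psi\|^2+\Ex\|Z\|^2+\beta .
\]
For every $\epsilon>0$ there is a trigonometric polynomial $S(t)=\sum_{m\ne0}e^{im\cdot t}S_m$ with coefficients in $\WW$ such that
\begin{itemize}
\item[(a)] $\Ex\,d_j(\Psi+S)\le CR\sqrt\beta+\epsilon$, where $C$ depends only on $n$;
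\item[(b)] $\|\sum_m\mathcal G(S_m)-\Ex\,\mathcal G(Z)\|\le\epsilon$, and $\sum_md_l(S_m)\le\Ex\,d_l(Z)+\epsilon$ for all $l\neq j$.
\end{itemize}
\end{prop}
\begin{proof}
We work in the representation in which $Q_j$ is multiplication by $x$, and drop the superscript $j$. The hypothesis controls the covariance of $Z$ only at equal points, so we first remove the correlations between different points. Let $\delta>0$; below, $o(1)$ refers to $\delta\to0$. All auxiliary random variables are chosen independently.

Let $\phi$ be a uniform angle, let $\xi$ have the Fej\'er distribution, with characteristic function $(1-|x|)_+$, and put
\[
\widetilde Z(x)=\sqrt2\cos(\xi x/\delta+\phi)\,Z(x).
\]
This vector is centred, and $\Ex\,\mathcal G(\widetilde Z)=\Ex\,\mathcal G(Z)$. By Lemma~\ref{sep} and dominated convergence, $\Ex\,d_l(\widetilde Z)=\Ex\,d_l(Z)+o(1)$ for $l\ne j$. The covariance kernel of $\widetilde Z$ is the second moment kernel of $Z$ multiplied by $(1-|x-x'|/\delta)_+$.

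The same covariance arises in a second way. Let $u$ be uniform in $[0,\delta)$, let $I_\nu=u+[\nu\delta,(\nu+1)\delta)$ for $\nu\in\Zl$, and let $\varepsilon_\nu$ be random signs. Two points lie in the same $I_\nu$ with probability $(1-|x-x'|/\delta)_+$. Hence $\sum_\nu\varepsilon_\nu1_{I_\nu}Z$ has the same covariance as $\widetilde Z$. Let $\Pi$ be the projection which averages over each $I_\nu$. It converges strongly to $\idty$, uniformly in $u$. By \eqref{rho},
\[
\rho(\widetilde Z,Z^\sharp)=o(1)\qquad\text{for}\qquad Z^\sharp=\sum_\nu\varepsilon_\nu1_{I_\nu}\Pi Z .
\]

Now fix $u$. Let $\psi_\nu$ and $w_\nu$ be the values of $\Pi\Psi$ and $\Ex(\Pi Z\otimes\Pi Z)$ on $I_\nu$, and put
\[
D_\nu=\Delta_j(\psi_\nu\otimes\psi_\nu+w_\nu),\qquad r_\nu=(\|D_\nu\|+2^{-|\nu|})\idty-D_\nu>0 .
\]
By \eqref{lip} we have $\delta\sum_\nu\|D_\nu\|\le\beta+o(1)$, and hence $\delta\sum_\nu\tr r_\nu\le2n\beta+o(1)$, uniformly in $u$. Lemma~\ref{point} applies to $\psi_\nu$ and $w_\nu+r_\nu$. It gives random vectors $y_\nu$, whose laws depend measurably on $u$, and which we take to be independent given $u$. The random vector $Y=\sum_\nu1_{I_\nu}y_\nu$ is centred and satisfies $d_j(\Pi\Psi+Y)=0$. Its covariance exceeds that of $Z^\sharp$ by a positive operator of trace at most $2n\beta+o(1)$. By \eqref{lip} and \eqref{rho},
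\[
\Ex\|Y\|^2\le2nR^2+o(1),\qquad\Ex\,d_j(\Psi+Y)=o(1),\qquad\rho(Y,\widetilde Z)\le\sqrt{2n\beta}+o(1).
\]

Fix a small $\delta$ and apply Cor.~\ref{trig} to $Y$ and $\widetilde Z$. As homogeneous functions take the $d_l$ and the real and imaginary parts of the entries of $\mathcal G$. This gives (b), and (a) follows from the bound on $\dW(S,Y)$ and \eqref{lip}.
\end{proof}

\subsection{Correcting all quadratures}\label{sec:all}

The next two propositions are proved together by induction on $j$. Their constants depend only on $k$ and $n$. The statements about imbalances are what allows the induction to continue.

\begin{prop}\label{step}
Let $1\le j\le k$. For every isotropic $\Psi$ and $\epsilon>0$ there is a simple random vector $\Phi$, whose values are isotropic and satisfy $\|\Phi\|\ge\|\Psi\|$, such that
\begin{itemize}
\item[(a)] $\Ex\|\Phi-\Psi\|^2\le C_jd_j(\Psi)+\epsilon$;
\item[(b)] $\Ex\,d_j(\Phi)\le\epsilon$, and $\Ex\,d_l(\Phi)\le d_l(\Psi)+\epsilon$ for $l<j$;
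\item[(c)] $\Ex\,d_l(\Phi)\le d_l(\Psi)+nC_jd_j(\Psi)+\epsilon$ and $\|\Ex\,b_l(\Phi)-b_l(\Psi)\|_1\le\epsilon$ for $l>j$.
\end{itemize}
\end{prop}

\begin{prop}\label{steps}
Let $0\le j\le k$. For every isotropic $\Psi$ and $\epsilon>0$ there is a simple random vector $\Phi$, whose values are isotropic and satisfy $\|\Phi\|\ge\|\Psi\|$, such that
\begin{itemize}
\item[(a)] $\Ex\|\Phi-\Psi\|^2\le C'_j\sum_{l\le j}d_l(\Psi)+\epsilon$;
\item[(b)] $\Ex\,d_l(\Phi)\le\epsilon$ for $l\le j$;
\item[(c)] $\|\Ex\,b_l(\Phi)-b_l(\Psi)\|_1\le\epsilon$ for $l>j$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Prop.~\ref{steps} for $j$, given Prop.~\ref{step} for $1,\dots,j$]
For $j=0$ take $\Phi=\Psi$. In general let $\Phi_0=\Psi$, and obtain $\Phi_h$ by applying Prop.~\ref{step} for the quadrature $h$, with tolerance $\eta$, to each value of $\Phi_{h-1}$. The numbers $D_h=\sum_{l\le j}\Ex\,d_l(\Phi_h)$ satisfy
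\[
D_h\le(1+knC_h)D_{h-1}+k\eta,\qquad\Ex\|\Phi_h-\Phi_{h-1}\|^2\le C_hD_{h-1}+\eta .
\]
This gives (a) for $\Phi=\Phi_j$ and small $\eta$. Parts (b) and (c) hold with $j\eta$ in place of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{step} for $j$, given Prop.~\ref{steps} for $j-1$]
Put $d=d_j(\Psi)$. If $d=0$ we take $\Phi=\Psi$. Otherwise let $0<\eta<\min(1,d)$.

\emph{Step 1: cancelling the imbalance.} Write $\Psi_a=P_{j,a}\Psi^j$. For $a<b$ define $Z_{ab}\in\WW$ by
\[
Z_{ab}^j=\sqrt{|\Psi_a|\,|\Psi_b|}\,\Bigl(\frac{\Psi_a}{|\Psi_a|}-\frac{\Psi_b}{|\Psi_b|}\Bigr),
\]
with value zero where the square root vanishes. Then $\sum b_j(Z_{ab})=-b_j(\Psi)$ and $\sum\|Z_{ab}\|^2=d$. The matrix $\mathcal G_0=\sum\mathcal G(Z_{ab})$ satisfies $\mathcal G_0\le d\idty$, and $\Delta_j\mathcal G_0=-\Delta_j\mathcal G(\Psi)=0$ because $\Psi$ is isotropic. Hence $d\idty-\mathcal G_0=\sum_\mu|v_\mu\rangle\langle v_\mu|$, with each $v_\mu$ in the range of some $P_{j,a}$. We add to our family the vectors $\varphi(x)v_\mu$, for a unit vector $\varphi\in\HH$; they have zero imbalance. The result is a family $Z_1,\dots,Z_M$ with
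\[
\sum_\nu b_j(Z_\nu)=-b_j(\Psi),\qquad\sum_\nu\mathcal G(Z_\nu)=d\idty .
\]

\emph{Step 2: using the induction hypothesis.} With a uniform angle $\phi$ put
\[
Z'=\sum_{\nu=1}^M\sqrt2\cos\bigl(\nu(\lambda Q_j+\phi)\bigr)Z_\nu .
\]
The cosines are orthonormal as functions of $\phi$, so $\Ex\,b_j(Z')=-b_j(\Psi)$. By Lemma~\ref{sep}, $\mathcal G(Z')\to d\idty$ uniformly in $\phi$ as $\lambda\to\infty$. We take $\lambda$ large, normalise, and approximate by a simple random vector. This gives $Z''$ with $\mathcal G(Z'')=d\idty$ and $\|b_j(\Psi)+\Ex\,b_j(Z'')\|_1\le\eta$.

The values of $Z''$ have squared norm $nd$ and defects at most $n^2d$. We apply Prop.~\ref{steps} for $j-1$, with tolerance $\eta$, to each of them. We obtain a simple random vector $Z$ with isotropic values and
\[
\Ex\|Z\|^2\le C_jd,\qquad\Ex\,d_l(Z)\le\eta\quad(l<j),\qquad\|b_j(\Psi)+\Ex\,b_j(Z)\|_1\le2\eta,
\]
where $C_j=2n+2kn^2C'_{j-1}+2$. In particular $\Ex\,\mathcal G(Z)=s\idty$ for some $s\ge0$.

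\emph{Step 3: the correction.} Let $S(t)=\sum_{m\neq0}e^{im\cdot t}S_m$, $t\in\Tl^N$, be given by Prop.~\ref{one} for $\Psi$ and $Z$, with tolerance $\eta$. Choose $\omega\in\Rl^N$ with rationally independent components, so that the numbers $m\cdot\omega$ are distinct and nonzero. Let $t$ be uniform, and let $\lambda$ be independent of $t$ with density
\[
p_L(\lambda)=\frac1{2|\lambda|\log L}\qquad\text{on }L\le|\lambda|\le L^2 .
\]
We put
\[
\Phi'=\Psi+\sum_me^{im\cdot t}\,e^{i\lambda(m\cdot\omega)Q_j}S_m .
\]
Then $(\Phi')^j(x)=\Psi^j(x)+\sum_me^{im\cdot(t+\lambda x\omega)}S^j_m(x)$, and $t+\lambda x\omega$ is uniform for each $x$ and $\lambda$. By Fubini's theorem
\[
\Ex\,d_j(\Phi')=\Ex\,d_j(\Psi+S)=O(\sqrt\eta),
\]
with a constant independent of $\eta$ and $L$. By Lemma~\ref{sep} and Prop.~\ref{one}\,(b), for large $L$ all values of $\Phi'$ satisfy
\begin{gather*}
\|\mathcal G(\Phi')-\mathcal G(\Psi)-s\idty\|\le2\eta,\qquad\|\Phi'-\Psi\|^2\le C_jd+2n\eta,\\
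d_l(\Phi')\le d_l(\Psi)+\Ex\,d_l(Z)+2\eta\qquad(l\ne j).
\end{gather*}
Here $\Ex\,d_l(Z)\le\eta$ for $l<j$, and $\Ex\,d_l(Z)\le nC_jd$ for $l>j$.

\emph{Step 4: the other imbalances.} Let $l\ne j$. The average of $(cv)\otimes(cv)$ over all phases $c$ is $\frac12|v\rangle\langle v|$. Hence Lemma~\ref{sep} and \eqref{shift} give
\[
\Ex\,b_l(\Phi')-b_l(\Psi)=\frac12\sum_m\Ex\,h_m\bigl(\,\cdot-\lambda\kappa_{lj}\,m\cdot\omega\bigr)+o(1),\qquad h_m=\Delta_l|S_m^l\rangle\langle S^l_m|,
\]
in $L^1$ as $L\to\infty$. For fixed $c\ne0$, the density of $c\lambda$ differs from $p_L$ by $O(1/\log L)$ in $L^1$. Moreover, $p_L$ has total variation $O(1/L)$, so that $\|h*p_L-(\int h)\,p_L\|_1\to0$ for every integrable $h$. The right hand side above therefore equals
\[
\frac12\,p_L\;\Delta_l\sum_m\mathcal G(S_m)+o(1).
\]
Since $\sum_m\mathcal G(S_m)$ is within $\eta$ of $s\idty$, its norm is at most $2\eta$ for large $L$.

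Finally, normalise $\Phi'$ to have Gram matrix $\mathcal G(\Psi)+s\idty$, and approximate it by a simple random vector $\Phi$. For small $\eta$ all claims follow from \eqref{lip}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Let $V_0=V_{\Psi_0}$ be any isometry, and put $D(\Psi)=\sum_jd_j(\Psi)$. We may assume that $D(\Psi_0)>0$, and set $\epsilon_\nu=4^{-\nu}D(\Psi_0)$. Given an isotropic $\Psi_\nu$, apply Prop.~\ref{steps} with $j=k$ and tolerance $\epsilon_\nu$. By Markov's inequality, one of the values $\Psi_{\nu+1}$ of $\Phi$ satisfies both
\[
\|\Psi_{\nu+1}-\Psi_\nu\|^2\le3\bigl(C_k'D(\Psi_\nu)+\epsilon_\nu\bigr)\qquad\text{and}\qquad D(\Psi_{\nu+1})\le3k\epsilon_\nu .
\]
So the $\Psi_\nu$ converge to an isotropic $\Psi$ with $D(\Psi)=0$, $\|\Psi\|\ge\|\Psi_0\|$ and $\|\Psi-\Psi_0\|\le C\sqrt{D(\Psi_0)}$. We rescale $\Psi$ to the norm of $\Psi_0$, which does not increase its distance from $\Psi_0$. Then $V=V_\Psi$ is an isometry, and (a) follows.

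Under the hypothesis of (b), with binnings $B^0_{j,a}$, the function $\Psi^j_0$ is within $C\eta$ of $\sum_a1_{B^0_{j,a}}P_{j,a}\Psi_0^j$. The latter has zero $j$th defect. Hence $D(\Psi_0)\le C\eta$ by \eqref{lip}, which proves (b).
\end{proof}

\begin{cor}\label{povm}
For arbitrary measurements $(E_{j,a})_{a=1}^r$ on $\Cx^n$, $j=1,\dots,k$, there are an isometry $V$ and binnings with $V^*\Qm_j(B_{j,a})V=E_{j,a}$ for all $j,a$.
\end{cor}
\begin{proof}
Each measurement has a Naimark dilation on $\Cx^n\otimes\Cx^r$. Any two isometries $\Cx^n\to\Cx^n\otimes\Cx^r$ differ by a unitary, so we can use the same one for all $j$. Apply Thm.~\ref{thm:main} to the resulting sharp measurements.
\end{proof}

\subsection{A single binning, and Schwartz operators}\label{sec:single}

So far the binnings depend on the measurements, and the encoded states are not claimed to be regular. Both points can be improved if the measurements are noisy, or if small errors are allowed.

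\begin{thm}\label{thm:single}
For each $r$ there is one binning $(B_a)_{a=1}^r$, depending only on $r$ and the angles, with the following properties.
\begin{itemize}
\item[(a)] For all sharp measurements $(E_{j,a})$ on a separable Hilbert space and all $\epsilon>0$, there is an isometry $V$ into $\HH$ with $\|\Qm_j(B_a)V-VE_{j,a}\|\le\epsilon$ for all $j,a$. In the finite-dimensional case we can take the range of $V$ in $\HH_0$.
\item[(b)] For all measurements $(E_{j,a})$ on $\Cx^n$ with invertible $E_{j,a}$ there is a quantum channel $\mathcal E$, whose output states have bounded photon number, such that $\tr[\mathcal E(T)\Qm_j(B_a)]=\tr[TE_{j,a}]$ for all $j,a$ and all states $T$.
\item[(c)] The projections $\Qm_j(B_a)$ generate the universal C*-algebra $\mathfrak A$ of $k$ sharp measurements with $r$ outcomes.
\end{itemize}
\end{thm}
\begin{proof}
Choose a sequence of $k$-tuples $(E^\nu_{j,a})$ of finite-dimensional sharp measurements such that every such tuple is the limit of a subsequence. Let $V_\nu$ and $B^\nu_{j,a}$ be given by Thm.~\ref{thm:main}. Choose bounded intervals $I_\nu$ with $\|\Qm_j(\Rl\setminus I_\nu)V_\nu\|\le1/\nu$ for all $j$.

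Pick $(q,p)$ such that the numbers $s_j=q\cos\theta_j+p\sin\theta_j$ are distinct and nonzero. If $t_\nu$ grows fast enough, the intervals $I_\nu+t_\nu s_j$ are pairwise disjoint for all $\nu$ and $j$. On $I_\nu+t_\nu s_j$ let $B_a$ coincide with $B^\nu_{j,a}+t_\nu s_j$, and put all remaining points into $B_1$. The isometries $V'_\nu=W(t_\nu q,t_\nu p)V_\nu$ then satisfy
\begin{equation}\label{approx}
\|\Qm_j(B_a)V'_\nu-V'_\nu E^\nu_{j,a}\|\le1/\nu .
\end{equation}
As $\HH_0$ is dense, this proves (a) in finite dimension.

For (b), consider the tuples of measurements on $\Cx^n$ which are realised by channels of the stated kind. They form a convex set, which is dense in the set of all tuples by (a) and Naimark dilation. A dense convex subset of a finite-dimensional convex set contains its relative interior. This interior includes all tuples of invertible operators.

The algebra $\mathfrak A$ is the unital free product of $k$ copies of $\Cx^r$. Its finite-dimensional representations separate points \cite{EL}. Let $\pi$ be the representation given by the $\Qm_j(B_a)$, and let $\sigma$ be a finite-dimensional one. By \eqref{approx}, along a subsequence $\pi(A)V'_\nu-V'_\nu\sigma(A)\to0$ for all $A\in\mathfrak A$, while $V_\nu'\to0$ weakly. Hence $\|\pi(A)+K\|\ge\|\sigma(A)\|$ for all compact $K$, so $\pi$ is faithful modulo the compact operators. This proves (c). By Voiculescu's theorem \cite{Voiculescu}, such a $\pi$ is approximately unitarily equivalent to $\pi\oplus\sigma$ for every unital representation $\sigma$ on a separable Hilbert space. This gives (a) in general.
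\end{proof}

\begin{remark}\rm
Invertibility cannot be dropped in (b). Suppose that a sharp measurement has two nonzero projections. Then an exact encoding produces nonzero wave functions $\psi^j$ which vanish on a set of positive measure. This is impossible for $\psi\in\HH_0$, and indeed for any analytic vector of the canonical operators.
\end{remark}

\section{Application 1: Bell correlations}\label{sec:bell}

Consider $m$ parties, each with $k$ settings and $r$ outcomes. The finite-dimensional quantum correlations are the arrays
\[
p(a_1,\dots,a_m|j_1,\dots,j_m)=\tr\bigl[T\,E^{1}_{j_1,a_1}\otimes\dots\otimes E^{m}_{j_m,a_m}\bigr],
\]
where $T$ is a state and the $E^h_j$ are measurements on finite-dimensional spaces. They form a convex set $\mathcal C$. We give each party a single mode and $k$ prescribed angles, distinct modulo $\pi$. A correlation is called \emph{homodyne} if it arises from a state on $\HH^{\otimes m}$ by binning the outcomes of these quadratures.

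\begin{thm}
\begin{itemize}
\item[(a)] Every correlation in $\mathcal C$ is homodyne.
\item[(b)] There are fixed binnings, one for each party, with which every point in the relative interior of $\overline{\mathcal C}$ arises from a state of bounded photon number.
\end{itemize}
In particular, for every Bell inequality the supremum of the violations by homodyne measurements on Schwartz operators equals the supremum over $\mathcal C$.
\end{thm}
\begin{proof}
For (a), take an isometry $V_h$ from Cor.~\ref{povm} for each party, and use the state $VTV^*$ with $V=V_1\otimes\dots\otimes V_m$. For (b), use the binnings of Thm.~\ref{thm:single}. The correlations arising from states of bounded photon number form a convex subset of $\mathcal C$. It is dense by Thm.~\ref{thm:single}\,(a) and Naimark dilation, so it contains the relative interior of $\overline{\mathcal C}$. The last claim follows, since the correlations of any state are limits of those of states of bounded photon number.
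\end{proof}

The position $Q+tP$ of a free particle at time $t$ is a multiple of a quadrature. So the same holds in the setting of \cite{KW}, where each party only measures the position of a freely moving particle, at one of $k$ prescribed times.

\section{Application 2: The Pauli problem}\label{sec:pauli}

The simplest case of Thm.~\ref{thm:main} extends the disjoint support theorem of \cite{AJ} from rational cotangents to arbitrary angles.

\begin{cor}
For every $n$ there are orthonormal $f_1,\dots,f_n\in\HH$ such that, for each $j$, the functions $F_jf_1,\dots,F_jf_n$ live on pairwise disjoint Borel sets. Consequently the distributions of $Q_1,\dots,Q_k$ in the state $\sum_ac_af_a$ depend only on the moduli $|c_a|$.
\end{cor}
\begin{proof}
Let $e_1,\dots,e_n$ be the standard basis, take $E_{j,a}=|e_a\rangle\langle e_a|$ for all $j$, and put $f_a=Ve_a$.
\end{proof}

With $c_a=n^{-1/2}e^{2\pi iab/n}$, $b=1,\dots,n$, we get $n$ mutually orthogonal states which none of the $k$ quadratures can tell apart. The case $n=2$ recovers the non-uniqueness theorem of Fang and Hou \cite{FH}.

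\section{Application 3: Operators of Fourier type 2}\label{sec:banach}

Let $T:X\to Y$ be a bounded operator between complex Banach spaces, and let $\mathcal F$ be the unitary Fourier transform on $\Rl$. One says that $T$ has \emph{Fourier type 2} if $\mathcal F\otimes T$ extends to a bounded operator $L^2(\Rl;X)\to L^2(\Rl;Y)$. We denote its norm by $\varphi_2(T)$. We also let $\gamma_2(T)$ be the infimum of $\|A\|\|B\|$ over all factorisations $T=AB$ through a Hilbert space.

Plancherel's theorem gives $\varphi_2(T)\le\gamma_2(T)$. Kwapie\'n \cite{Kwapien} proved that a space whose identity operator has Fourier type 2 is isomorphic to a Hilbert space. His argument uses the hypothesis twice, once for type and once for cotype, so it does not apply to a single operator. Whether every operator of Fourier type 2 factors through a Hilbert space is left open in \cite{PW,Hinrichs}, and we know of no later solution.

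\begin{thm}
For every bounded operator $T$ we have $\gamma_2(T)=\varphi_2(T)$. In particular, $T$ has Fourier type 2 if and only if it factors through a Hilbert space.
\end{thm}
\begin{proof}
We use the standard criterion \cite[Thm.~2.4]{Pisier}: $\gamma_2(T)\le C$ if and only if
\begin{equation}\label{crit}
\sum_b\Bigl\|\sum_aU_{ba}Tx_a\Bigr\|^2\le C^2\sum_a\|x_a\|^2
\end{equation}
for all $n$, all unitary $n\times n$ matrices $U$, and all $x_1,\dots,x_n\in X$.

Given $U$, let $(u_b)$ be the orthonormal basis with $e_a=\sum_bU_{ba}u_b$. Apply Thm.~\ref{thm:main} with $Q_1=Q$, $Q_2=P$, $E_{1,a}=|e_a\rangle\langle e_a|$ and $E_{2,b}=|u_b\rangle\langle u_b|$. The unit vectors $f_a=Ve_a$ live on disjoint sets, so do the unit vectors $g_b=\mathcal FVu_b$, and $\mathcal Ff_a=\sum_bU_{ba}g_b$. Hence $f=\sum_af_a\otimes x_a$ has squared norm $\sum_a\|x_a\|^2$, and the squared norm of
\[
(\mathcal F\otimes T)f=\sum_bg_b\otimes\sum_aU_{ba}Tx_a
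\]
is the left hand side of \eqref{crit}. So \eqref{crit} holds with $C=\varphi_2(T)$.
\end{proof}

\section{Conclusions}

Finitely many quadratures are, in a precise sense, not special at all. As soon as they do not commute and arbitrary binnings are allowed, they contain every family of equally many finite-dimensional measurements, and with a single binning they generate the universal C*-algebra. Therefore any limitation of homodyne detection in such tasks has to come from further constraints, for instance on the energy, the resolution, or the form of the binning.

Our construction gives no useful bounds on these resources, since already the box in Lemma~\ref{rearr} has dimension $2^M$. It would be interesting to know how much energy is needed to imitate given measurements to a given precision. Two qualitative questions also remain open here: whether the exact isometry in Thm.~\ref{thm:main} can be chosen with range in the Schwartz functions, and whether the theorem holds without error for observables on an infinite-dimensional space.

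\end{document}
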